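\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry,enumerate}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sn}{\mathfrak{S}_n}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title{Moduli of covers of elliptic curves of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any $g\geq 4$, we prove that the moduli space of primitive genus-$g$ covers of elliptic curves of degree $d$, with unordered branch points, is of general type for all but finitely many $d$. Equivalently, all but finitely many of the $d$-elliptic loci in $M_g$ are of general type. When the elliptic curve is fixed, which is the case of the closed leaves of the isoperiodic foliation, we prove the same result for any $g\geq 3$. In both cases the canonical volume grows at least like $d^{2g-1}$.
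\end{abstract}
\maketitle

\section{Introduction}

\subsection{Summary of the results}
This paper is about the birational geometry of the moduli space $H_{g,d}$ of degree-$d$ covers $f\colon X\to E$, where $X$ has genus $g$ and $E$ has genus $1$. We consider \emph{primitive} covers, those that do not factor through a non-trivial isogeny, and we do not order the branch points. The space $H_{g,d}$ is irreducible of dimension $2g-2$. Its image in $M_g$ is the \emph{$d$-elliptic locus}; for $d=2$ this is the locus of bielliptic curves.

In Theorem \ref{main} we prove that, \emph{for every $g\geq4$, the space $H_{g,d}$ is of general type for all sufficiently large $d$}, with canonical volume at least a constant times $d^{2g-1}$. In Corollary \ref{locus} we deduce the same for the $d$-elliptic locus. In Theorem \ref{fixed} we prove the corresponding result, for every $g\geq3$, for the moduli space $H_{g,d}(E)$ of covers of a fixed elliptic curve up to translation. The spaces $H_{g,d}(E)$ are the closed leaves of the isoperiodic foliation of the Hodge bundle \cite{cdf}.

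The usual way to prove such a statement is to compare the canonical class with an effective divisor of small slope on $\Mb_g$, as in \cite{hm}. This is not enough here. On a natural partial compactification, the canonical class of $H_{g,d}(E)$ is the restriction of $12\lambda-2\delta$. This class does not depend on $d$, and its slope $6$ is smaller than the slope of every Brill--Noether divisor.

Our proof rests on the fact that some parts of the boundary become \emph{negligible} when $d$ grows. With respect to a polarization that does not depend on $d$, the compactified moduli space has degree at least a constant times $d^{2g-1}$. In Proposition \ref{degrees} we show that the following have degree $o(d^{2g-1})$:
\begin{enumerate}
\item the divisors where $X$ acquires a non-separating node over a smooth $E$, or where $f$ contracts a subcurve of positive genus;
\item a suitable Cartier divisor supported on the whole locus where $E$ is nodal.
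\end{enumerate}
Both estimates are reduced to counts of square-tiled surfaces. They allow us to require a large order of vanishing along these loci, so that we never have to analyze the singularities there. Only curves of compact type remain, and for these Moriwaki's inequality and a Reid--Tai computation suffice.

\subsection{Literature and the state of the art}
Our starting point is the work of Pagani \cite{pagani} on abelian covers of elliptic curves. He proves that the moduli spaces of totally ramified abelian covers with $n$ ordered branch points are birational to $M_{1,n}$; in particular their Kodaira dimension is at most $1$. For covers that are not abelian, Kanev \cite{kanev} has proved unirationality results, which imply that $H_{g,d}(E)$ is unirational for $d=3,4,5$ and $g$ large. The irreducibility of $H_{g,d}(E)$ is due to Gabai and Kazez \cite{gk}, and Bujokas \cite{bujokas} has given an algebraic proof.

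In genus $2$ our results are known: $H_{2,d}(E)$ is birational to the modular curve $X(d)$ \cite{kani}, and the surfaces $H_{2,d}$ are of general type for large $d$ by Hermann \cite{hermann} and Kani--Schanz \cite{ks}. Those proofs use that the moduli space is birational to a locally symmetric variety. We are not aware of an earlier determination of the Kodaira dimension for all large $d$ in any genus $g\geq4$. Related results are those of Farkas--Mullane \cite{fm} on covers of $\mathbb{P}^1$ with ordered branch points, and those of Chen--Costantini--M\"oller \cite{ccm} on strata of differentials.

The idea of showing that the obstructions to extending pluricanonical forms are of lower order comes from the theory of modular varieties; see Tai \cite{tai} and O'Grady \cite{og}. In place of a toroidal compactification we use the space of multi-scale differentials \cite{bcggm}, and the description of the closures of linear subvarieties by Benirschke, Dozier and Grushevsky \cite{ben,bdg}. Our recursion over level graphs is modelled on those of \cite{cmz,cms}. The count of square-tiled surfaces by cylinder diagrams follows Zorich \cite{zorich}.

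\subsection{Further directions}
We leave two questions open. The first is the case of $H_{3,d}$ with varying $E$, where the moduli stack has divisors of non-trivial automorphisms and Lemma \ref{reidtai} fails. The second is the size of the threshold: we give no explicit bound on $d$, and our method does not show that one bound works for all $g$.

\subsection{Notation}
We work over $\CC$, and divisor classes have rational coefficients. Except in Section \ref{genus2} we fix $g\geq3$, set $n:=2g-2$, and assume $d>4g+2$. The constants implied by $\ll$ do not depend on $d$ or on $E$, and $o(\cdot)$ refers to $d\to\infty$. The volume of a class $L$ on a projective variety of dimension $m$ is $\vol(L)=\limsup m!\,h^0(kL)/k^m$. The canonical volume of a variety is the volume of the canonical class of a smooth projective model.

On $\Mb_g$ we have the universal curve $\pi$, the Hodge bundle $\EE$, and the classes $\lambda$, $\delta=\delta_0+\delta^s$ with $\delta^s:=\sum_{i\geq1}\delta_i$, and $\kappa=12\lambda-\delta$. We write $\cP\to\Mb_g$ for the bundle of lines in $\EE$, and $\eta\subset\EE$ for the tautological line bundle.

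\section{Moduli spaces of covers of elliptic curves}

\subsection{General setting}

\begin{definition}
Let $\cG$ be the stack of degree-$d$ maps $f\colon X\to E$ such that
\begin{enumerate}
\item $X$ is a stable curve of compact type and genus $g$, and $E$ is a smooth curve of genus $1$ without a chosen origin;
\item $f_*\colon H_1(X,\ZZ)\to H_1(E,\ZZ)$ is surjective;
\item $f$ contracts no component of positive genus.
\end{enumerate}
Isomorphisms are commutative squares. We let $\cH\subset\cG$ be the open substack where $X$ is smooth, and $H_{g,d}$ its coarse space. The Jacobian of $E$ defines a morphism $\cG\to\cM_{1,1}$. For a point $E\colon\operatorname{Spec}\CC\to\cM_{1,1}$, we let $H_{g,d}(E)$ be the coarse space of the fiber of $\cH$.
\end{definition}

Write $E=\CC/\Lambda$ and $\omega:=f^*dz$. The line spanned by $\omega$ defines a morphism $\cG\to\cP$, and $\eta$ restricts to the pull-back of the Hodge bundle of $\cM_{1,1}$. The periods of $\omega$ form the lattice $\Lambda$, so $\omega$ determines $f$.

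For a component $C$ of $X$, let $P_C$ be the divisor of nodes on $C$. If $C$ has positive genus, let $R_C$ be the divisor of $\omega|_C$.

\begin{proposition}\label{tangent}
The morphism $\cG\to\cM_{1,1}$ is smooth of relative dimension $n-1$, and $\cG\setminus\cH$ is a relative normal crossing divisor. The relative cotangent bundle is the cokernel of the multiplication $\EE\otimes\eta\to\pi_*(\Omega_\pi\otimes\omega_\pi)$. The relative tangent space $V$ at $f$ fits in an exact sequence
\begin{equation}\label{seq}
0\to\bigoplus_C V_C\to V\to\bigoplus_{\text{nodes }x}T_{x'}\otimes T_{x''}\to0,
\end{equation}
where $x',x''$ are the branches at $x$. If $C$ has positive genus, then $V_C=H^0(\cO_{R_C+P_C})/\CC$, compatibly with the automorphisms that preserve $\omega$.
\end{proposition}

\begin{proof}
By the deformation theory of stable maps, $V$ is the kernel of the map $\operatorname{Ext}^1(\Omega_X,\cO_X)\to H^1(\cO_X)$ induced by $\omega$, and the obstructions lie in its cokernel. On locally trivial deformations this map is the sum of the maps $H^1(C,T_C(-P_C))\to H^1(C,\cO_C)$, whose kernels we call $V_C$. If $C$ has positive genus, the sequence
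\[
0\to T_C(-P_C)\xrightarrow{\ \omega\ }\cO_C\to\cO_{R_C+P_C}\to0
\]
shows that this map is onto and computes $V_C$. If $C$ is rational its target is zero. All the statements follow.
\end{proof}

In particular the zeros of $\omega$ on a smooth $X$ can be unfolded independently, so simply branched covers are dense. By \cite{gk}, the spaces $H_{g,d}(E)$ and $H_{g,d}$ are then irreducible.

\subsection{The canonical class}
On $\cP$, consider the multiplication map $\EE\otimes\eta\to\pi_*\omega_\pi^2$. It induces a map
\begin{equation}\label{wedge}
{\bigwedge}^{n-1}\pi_*\omega_\pi^2\longrightarrow Q:=\det\pi_*\omega_\pi^2\otimes\det(\EE\otimes\eta)^{-1},
\end{equation}
whose image is $\mathfrak a\cdot Q$ for some ideal sheaf $\mathfrak a$. The zero locus of $\mathfrak a$ consists of the pairs $(X,\omega)$ such that $\omega$ vanishes on a connected subcurve of positive arithmetic genus.

By Mumford's formula, $Q$ has class $\kappa-g\eta$. The determinant of $\pi_*(\Omega_\pi\otimes\omega_\pi)\to\pi_*\omega_\pi^2$ has divisor $\delta$ \cite{hm}, and the cotangent bundle of $\cM_{1,1}$ is the square of its Hodge bundle. By Proposition \ref{tangent}, the canonical bundle $K_{\cG}$ is therefore the restriction of
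\[
L:=Q\otimes\eta^2(-\delta^s),\qquad\text{of class }\kappa-(g-2)\eta-\delta^s .
\]

We need two known results. Korotkin and Zograf \cite{kz} prove that the closure $T\subset\cP$ of the locus of smooth curves with a multiple zero of $\omega$ has class
\[
T=24\lambda-(6g-6)\eta-2\delta_0-3\delta^s .
\]
Moriwaki \cite{moriwaki} proves that $x\lambda-\sum y_i\delta_i$ is weakly positive over $\cM_g$ if and only if
\begin{equation}\label{mor}
x\geq0,\qquad gx\geq(8g+4)y_0,\qquad i(g-i)x\geq(2g+1)y_i\quad(i\geq1).
\end{equation}
The sum of such a class and an ample class has stable base locus contained in the boundary of $\Mb_g$.

\begin{lemma}\label{decomp}
If $g\geq4$ we can write
\[
L=\tfrac38T+a\eta+A_{\cP}+M,
\]
where $a\geq4$, the class $A_{\cP}$ is ample on $\cP$, and $M$ is a class on $\Mb_g$ with stable base locus in the boundary. If $g\geq3$ we can write $L=a'\eta+A'_{\cP}+M'$, with $a'\in\mathbb{Q}$ and $A'_{\cP}$, $M'$ of the same kind.
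\end{lemma}

\begin{proof}
We have
\[
L=\tfrac38T+\tfrac{5g-1}{4}\eta+\left(3\lambda-\tfrac14\delta_0-\tfrac78\delta^s\right)
=-(g-2)\eta+\left(12\lambda-\delta_0-2\delta^s\right).
\]
The first class in parentheses satisfies \eqref{mor} strictly for $g\geq4$, and the second does so for $g\geq3$. So each is the sum of an ample class $A_0$ on $\Mb_g$ and of a class with stable base locus in the boundary. Finally, $A_0-\epsilon\eta$ is ample on $\cP$ for small $\epsilon>0$.
\end{proof}

\subsection{An example: the genus-$2$ case}\label{genus2}
The mechanism of our proof can be seen on the compactification $X(d)$ of $H_{2,d}(E)$. The relation $10\lambda=\delta_0+2\delta_1$ turns the canonical class $12\lambda-2\delta$ into $2\lambda-\delta_0$. So $\lambda$ absorbs the separating nodes, for a reason that does not depend on $d$. The divisor $\delta_0$ consists of the cusps of $X(d)$, and $\deg\delta_0/\deg\lambda=12/d$. It is negligible for large $d$, and the canonical class is positive as soon as $d>6$.

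\subsection{Covers with automorphisms}
Let $v$ be a divisorial valuation of a function field, and let $\theta$ be a rational $k$-canonical form. We write $\ord_v^{\log}\theta$ for $k$ plus the order of $\theta$ along $v$, on a model where $v$ is a divisor. The form is regular on a smooth projective model if and only if $\ord_v^{\log}\theta\geq k$ for all $v$. In a finite extension, $\ord_v^{\log}$ gets multiplied by the ramification index.

Suppose that $v$ has a center on a smooth Deligne--Mumford stack $\mathcal Y$ with trivial generic stabilizer. After a ramified extension we obtain a map from the valuation ring to a chart of $\mathcal Y$. Dividing orders by the ramification index, we define $v(D)\in\mathbb{Q}$ for a divisor or an ideal $D$, and the logarithmic order $a_{\mathcal Y}(v)$ of a local generator of $K_{\mathcal Y}$. Thus
\begin{equation}\label{logord}
\ord_v^{\log}\theta=k\,a_{\mathcal Y}(v)+v(\dv_{\mathcal Y}\theta).
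\end{equation}
The monodromy around $v$ is an automorphism $\varphi$ of the center, which we call the \emph{inertia} of $v$. If its eigenvalues on the tangent space are $e^{2\pi ix_j}$ with $0\leq x_j<1$, its \emph{age} is $\sum x_j$. We use the estimate that underlies the Reid--Tai criterion \cite{tai}: for local coordinates $y_j$ that diagonalize $\varphi$,
\begin{equation}\label{rt}
a_{\mathcal Y}(v)\geq\sum v(y_j)\geq\age(\varphi),
\end{equation}
and $a_{\mathcal Y}(v)\geq1$ if $\varphi$ is trivial.

\begin{lemma}\label{age}
A non-trivial automorphism $\varphi$ of a point of $\cG$ with $\varphi^*\omega=\omega$ has age at least $1$ on $V$.
\end{lemma}

\begin{proof}
We use repeatedly that an automorphism which cyclically permutes $c$ summands of dimension $w$ has age at least $w(c-1)/2$ on their sum.

Suppose that $X$ is smooth. Let $q\colon X\to X'$ be the quotient by $\varphi$, so that $\omega=q^*\omega'$ with $\omega'$ holomorphic. If $X'$ had genus $1$, then $q$ would factor through $f$. This is impossible, because the order of $\varphi$ is at most $4g+2<d$ by Wiman's bound. So $\omega'$ has at least two zeros, counted with multiplicity. As $R_X\geq q^*\dv\omega'$, the space $H^0(\cO_{R_X})$ contains two copies of the regular representation of $\langle\varphi\rangle$, and the age is at least $1$.

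Suppose that $\varphi$ exchanges the two branches at a node. Then $g$ is even, so $g\geq4$. The two halves of $X$ give two summands of dimension $g-2$ in the graded space of \eqref{seq}. These are exchanged, and the age is at least $(g-2)/2\geq1$.

In the remaining case $X$ is singular and $\varphi$ fixes a vertex of the dual tree. Call a component \emph{active} if $\varphi$ preserves it and acts on it non-trivially. There is an active component: otherwise the neighbors of a preserved component would be preserved, and $\varphi$ would be trivial. An active component $C$, on which $\varphi$ has order $c$, contributes at least $(c-1)/2$ to the age, in the following way.
\begin{enumerate}
\item If $C$ has positive genus, then $R_C$ contains the ramification divisor of $C\to C/\langle\varphi\rangle$. So $R_C+P_C$ contains a whole scheme-theoretic fiber of this map, and $V_C\oplus\CC$ contains the regular representation.
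\item If $C$ is rational, it carries at least three nodes, hence an orbit of $c$ nodes. We use the corresponding node summands of \eqref{seq}.
\end{enumerate}
These contributions come from distinct summands, since a node that is moved lies on at most one preserved component. So we may assume that there is only one active component $C$, and that $c=2$. There is then a node of $C$ whose summand has not been used. If it is moved, its orbit contributes $1/2$. If it is fixed, $\varphi$ acts by $-1$ on its branch on $C$ and trivially on the other branch, so it contributes $1/2$ again.
\end{proof}

A general divisor of degree $n\geq4$ on a genus-$1$ curve has no symmetry. Together with Lemma \ref{age}, this shows that $\cG$ and its fibers have trivial generic stabilizer.

The automorphisms that do not preserve $\omega$ are handled by comparison with the space of branch divisors. Let $J$ be the divisor of the Eisenstein series $E_4$ of the target curve; it has class $4\eta$.

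\begin{lemma}\label{reidtai}
If $g\geq4$, every divisorial valuation $v$ with center on $\cG$ satisfies
\[
a_{\cG}(v)+\tfrac38v(T)+v(J)\geq1 .
\]
\end{lemma}

\begin{proof}
Let $\cB$ be the stack quotient by $\Sn$ of the stack of smooth genus-$1$ curves with $n$ points $z_1,\dots,z_n$, which need not be distinct. The branch divisor makes the function field of $\cG$ a finite extension of that of $\cB$. So $v$ restricts to $u\,v'$, where $u\geq1$ is an integer and $v'$ is a divisorial valuation with center on $\cB$.

A local generator of $K_{\cB}$ is $\Omega=d\tau\wedge d(z_2-z_1)\wedge\dots\wedge d(z_n-z_1)$, where $\tau$ is the modulus of $E$. Its square is symmetric, so it is locally a meromorphic bicanonical form on $\cG$. We claim that $\dv_{\cG}\Omega^2\leq T$. On $\cH\setminus T$ the functions $\tau$ and $z_i-z_1$ are coordinates. At a general point of $T\cap\cH$ two branch points differ by $t^{3/2}$, where $t$ is a transverse coordinate, so $\Omega^2$ has a simple zero. At a general point of the boundary they differ by $t^{1/2}$, so $\Omega^2$ has a pole. This proves the claim, and \eqref{logord} gives
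\begin{equation}\label{flat}
a_{\cG}(v)+\tfrac12v(T)\geq u\,a_{\cB}(v'),\qquad\text{hence}\qquad
a_{\cG}(v)+\tfrac38v(T)\geq\tfrac34u\,a_{\cB}(v').
\end{equation}

The inertia of $v'$ permutes the points by some $\sigma\in\Sn$ and acts on the tangent line of $E$ by $e^{2\pi ix}$, with $0\leq x<1$. If $x=0$, the rational sections of $\eta$ have integral order at $v'$, hence at $v$. The inertia of $v$ then preserves $\omega$, and $a_{\cG}(v)\geq1$ by Lemma \ref{age}.

Suppose that $x\neq0$, and write $\{\cdot\}$ for the fractional part. A cycle of $\sigma$ of length $c$ contributes $\{cx\}+(c-1)/2$ to the age. Taking into account the translations and the modulus, we get
\[
a_{\cB}(v')\geq\sum_{\text{cycles of }\sigma}\left(\{cx\}+\frac{c-1}{2}\right)-x+\{2x\},
\]
where the lengths $c$ add up to $n\geq6$. There are four cases.
\begin{enumerate}
\item If $x\in\{\frac13,\frac23,\frac34,\frac56\}$, each summand is at least $c/3$, so $a_{\cB}(v')\geq5/3$.
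\item If $x=\frac14$, each summand is at least $c/4$, so $a_{\cB}(v')\geq7/4$.
\item If $x=\frac16$, each summand is at least $c/6$, so $a_{\cB}(v')\geq7/6$. Here $j(E)=0$, so we also have $v(J)\geq1/3$.
\item If $x=\frac12$, each summand is at least $c/4$, with equality only for $c=2$. So $a_{\cB}(v')\geq(g-2)/2\geq1$. Moreover $a_{\cB}(v')\in\frac12\ZZ$, because the inertia preserves $\Omega^2$.
\end{enumerate}
The lemma follows from \eqref{flat}, unless we are in case (4) with $a_{\cB}(v')=1$. Then $n=6$, the permutation $\sigma$ is a product of three disjoint transpositions, and equality holds in \eqref{rt}. The center of $v'$ is therefore a whole component of the fixed locus, whose general point is a configuration $\{\pm z_1,\pm z_2,\pm z_3\}$ of distinct points. Hence $v(T)=0$, and the first inequality in \eqref{flat} gives $a_{\cG}(v)\geq1$.
\end{proof}

\section{The boundary in large degree}

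\subsection{The compactification by multi-scale differentials}
Let $W$ be the moduli stack of projectivized multi-scale differentials of genus $g$ with $n$ ordered simple zeros \cite{bcggm}. It does not depend on $d$. We recall what we need of it.

The stack $W$ is smooth and proper, and $\Sn$ acts on it. Its boundary has normal crossings, and consists of the divisor $D_h$ of curves with a horizontal node and of the \emph{vertical divisors} $D_\Gamma$, indexed by graphs with two levels and no horizontal edge. Near a point with levels $0,-1,\dots,-\ell$, the vertical divisors have equations $t_1,\dots,t_\ell$. The differential on level $-i$ is the limit of $\omega/(t_1^{l_1}\cdots t_i^{l_i})$, for certain positive integers $l_j$. The differential on the top level, extended by zero, defines a morphism $W\to\cP$. The interior of $W$ is the preimage of the locus of smooth curves with simple zeros, and it is an $\Sn$-torsor over this locus.

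By \cite[Theorem 1.1]{ccm} and its proof, a linear combination of the vertical divisors is relatively ample over the projectivized Hodge bundle of $\Mb_{g,n}$. As $\kappa_1$ is ample on $\Mb_{g,n}$, we can fix an $\Sn$-invariant ample class $A$ on $W$ that is a linear combination of $\kappa_1$, $\eta$ and the $D_\Gamma$.

A \emph{vertical stratum} $S$ is an irreducible component of an intersection of vertical divisors; we include $S=W$. It is smooth \cite{cmz}, and we let $S^\circ$ be the open part where the level graph does not degenerate further. For a point of $S^\circ$ we write $X^\top$ for the union of the top level components, and $\Sigma\subset X^\top$ for the set of nodes and marked points on it. On a nearby smooth curve $X$, we write $X^\bot$ for the subsurface that degenerates to the lower levels. Let $r(S)$ be the number of connected components of the union of $X^\bot$ and the marked points. There is an exact sequence
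\begin{equation}\label{homology}
H_1(X^\bot,\ZZ)\to H_1(X,\ZZ)\to H_1(X^\top,\Sigma;\ZZ)\to\ZZ^{r(S)-1}\to0 .
\end{equation}

\begin{definition}
A vertical stratum is \emph{bad} if the first map in \eqref{homology} is not zero. We let $D_{\rm bad}$ be the sum of the bad vertical divisors.
\end{definition}

Every vertical stratum contained in a bad one is bad. The pull-back of $\mathfrak a$ to $W$ vanishes only on $D_{\rm bad}$. A point outside $D_h\cup D_{\rm bad}$ is a curve of compact type whose lower level components are all rational.

Let $Z\subset W$ be the closure of the preimage of the simply branched locus of $\cH$. In period coordinates this locus is defined by the vanishing of the periods on $\ker f_*\subset H_1(X,\ZZ)$. So the following result applies to it.

\begin{theorem}[\cite{ben}; {\cite[Theorem 1.6, Corollary 1.8 and Section 4]{bdg}}]\label{linear}
Consider a local branch, at a point $x\in W$, of the closure of an algebraic subvariety that is locally linear in period coordinates.
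\begin{enumerate}
\item The branch is the product of a smooth germ, on which $t_1,\dots,t_\ell$ are part of a coordinate system, and of a toric germ whose boundary is cut out by $D_h$.
\item If $x\notin D_h$, the branch is smooth, and it is cut out by holomorphic equations determined by its linear equations. Its intersection with the stratum of $x$ is defined by restricting each linear equation to the highest level that it involves.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{cusp}
The $j$-invariant of the target extends to a morphism from the normalization of $Z$ to $\mathbb{P}^1$. Its fibers have class $12\eta$, and the fiber over $\infty$ is set-theoretically the preimage of $D_h$.
\end{lemma}

\begin{proof}
Consider a one-parameter family of covers with semistable reduction. The maps $f^*$ and $f_*$ extend to the Hodge bundles of $E$ and $X$, and $f_*f^*=d$. So the Hodge bundle of $E$ coincides with $\eta$ also at the special point.

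If $E$ degenerates, $f_*$ is surjective on the toric parts of the Jacobians. Then $\omega$ has a non-zero residue at some node, and this node is horizontal. Conversely, a horizontal node is the limit of flat cylinders of unbounded modulus. These do not exist if $E$ does not degenerate, since then the area is bounded above and the circumferences are bounded below. Hence $j$ is locally bounded off $D_h$ and tends to $\infty$ along $D_h$, so it extends. Finally, $E_4^3$ and the discriminant are sections of $\eta^{12}$ without common zeros.
\end{proof}

\begin{lemma}\label{strata}
The stack $Z\setminus D_h$ is smooth and transverse to the vertical strata. For each vertical stratum $S$ there is an algebraic subvariety $U_S\subset S^\circ$, independent of $d$ and defined by linear conditions on the periods of the lower levels, with the following properties.
\begin{enumerate}
\item The intersection $Z\cap S^\circ$ is locally cut out in $U_S$ by linear conditions on the periods of the top level. These define a projective space of dimension $r(S)$, on which the modulus of $E$ is a coordinate.
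\item If $r(S)=1$, then at each point of $Z\cap S^\circ$ the top level is a degree-$d$ cover $X^\top\to E$ that sends $\Sigma$ to one point and is unramified outside $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a branch of $Z$ at $x\in S^\circ$, and scale $\omega$ so that it converges to the top level differential. By Lemma \ref{cusp} the lattices $\Lambda$ stay in a compact set, so an absolute period that tends to zero is eventually zero. This applies to the cycles in $X^\bot$, and in particular to the vanishing cycles. The period of any absolute cycle therefore converges to the period at $x$ of its image in $H_1(X^\top,\Sigma;\ZZ)$, and $\ker f_*$ is the kernel of this limiting period map. So $x$ determines the linear equations of the branch. By Theorem \ref{linear} there is only one branch, which is smooth and transverse to the strata.

The equations that do not involve the top level are given by the whole image of $H_1(X^\bot,\ZZ)$, which does not depend on $d$. Let $U_S$ be the locus that they define in $S^\circ$. It is algebraic: the equations say that the lower level differentials are exact, and impose linear relations on the values of their primitives at the special points. By \eqref{homology}, the image of $\ker f_*$ in $H_1(X^\top,\Sigma;\ZZ)$ has corank $2+(r(S)-1)$, which proves (1). If $r(S)=1$, the same sequence shows that all the relative periods of $(X^\top,\Sigma)$ lie in $\Lambda$. This proves (2), the degree being given by the area.
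\end{proof}

The fiber of $j$ over $\infty$ is not negligible, since it is linearly equivalent to any other fiber. We replace it with a smaller Cartier divisor having the same support. Let $\widetilde W$ be the blow-up of $W\times\mathbb{P}^1$ along $D_h\times\{\infty\}$, let $D_\infty$ be the exceptional divisor, and let $F$ be the class of a fiber over $\mathbb{P}^1$. For a valuation $v$ centered over $\infty$ we have
\[
v(D_\infty)=\min\big(v(1/j),\,v(D_h)\big).
\]
Let $\widetilde Z\subset\widetilde W$ be the closure of the graph of $j$, and let $\widetilde Z_S$ be its intersection with the preimage of $S$.

By Theorem \ref{linear} and Lemma \ref{cusp}, on the normalization of $Z$ both $1/j$ and the equation of $D_h$ are locally monomials on the toric factor, up to units. The blow-up therefore only modifies that factor. It follows that $\widetilde Z_S$ has the expected dimension and has no component over $\infty$. By Lemma \ref{strata} it is generically reduced. In particular, if $S'\subset S$ is a vertical stratum of codimension $1$, then $S'\cdot\widetilde Z_S=\widetilde Z_{S'}$, the intersection being taken in $S$.

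\subsection{The degrees of the boundary divisors}
This section is devoted to the following estimate.

\begin{proposition}\label{degrees}
We have
\[
A^n\cdot\widetilde Z\ \gg\ A^{n-1}\cdot F\cdot\widetilde Z\ \gg\ d^{2g-1},
\qquad
A^{n-1}\cdot(D_{\rm bad}+D_\infty)\cdot\widetilde Z=o(d^{2g-1}).
\]
\end{proposition}

The idea for the upper bound is to move $A$ into the vertical boundary, repeatedly, until the top level has no moduli other than the modulus of $E$. The top level is then a square-tiled surface, and the lower levels contribute a factor that is bounded independently of $d$.

If $r(S)=1$, let $N_S(d)$ be the number of covers $X^\top\to E$ as in Lemma \ref{strata}(2), with the genera and ramification prescribed by $S$. It does not depend on $E$, so we can think of these covers as surfaces tiled by $d$ squares. Such a surface is a union of horizontal cylinders, with circumferences $\mu_i$ and heights $h_i$. We define its \emph{weight} to be $\min(1,\sum h_i/\mu_i)$, and we let $N'_S(d)$ be the sum of the weights. If $r(S)>1$ we set $N_S(d)=N'_S(d)=0$.

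For a vertical stratum $S$ with $e=\dim\widetilde Z_S$, we put
\[
\alpha_S:=A^e\cdot\widetilde Z_S,\qquad\beta_S:=A^{e-1}\cdot D_\infty\cdot\widetilde Z_S .
\]

\begin{lemma}\label{recursion}
With $S'$ running over the vertical strata of codimension $1$ in $S$, we have
\[
\alpha_S\ll N_S(d)+\sum\alpha_{S'},\qquad\beta_S\ll N'_S(d)+\sum\beta_{S'}.
\]
\end{lemma}

\begin{proof}
Let $\rho\colon S\to M^\bot$ be the morphism that records the pointed stable curves on the lower levels. Its target is a finite quotient of a product of moduli spaces of pointed stable curves. We first claim that
\begin{equation}\label{AonS}
A|_S=c\,\eta+\chi+\sum c_{S'}S',
\end{equation}
where $c$ and the $c_{S'}$ are constants and $\chi$ is pulled back by $\rho$.

It is enough to check this on the complement of the $S'$. There the differential on level $-i$ generates a line bundle of class $\eta_i=\eta+l_1D_1+\dots+l_iD_i$, where $D_j$ is the vertical divisor $t_j=0$. It vanishes identically on no component of that level. Hence the logarithmic dualizing sheaf of the level is $\eta_i$ twisted by a divisor supported at the marked points and vertical nodes. Since this sheaf is trivial along those sections, the $\kappa_1$-class of the level is a positive multiple of $\eta_i$. So $\kappa_1$ and the $D_j$ are linear combinations of $\eta$ and of the $\kappa_1$-classes of the lower levels. This proves \eqref{AonS}.

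On an effective cycle, the degree of a fixed product of divisor classes is bounded in absolute value by a constant times the degree with respect to $A$. Moreover $\eta^2$ and $\eta\cdot D_\infty$ are numerically zero on $\widetilde Z$, by Lemma \ref{cusp}. Therefore \eqref{AonS} gives
\begin{align*}
\alpha_S&\ll|\chi^e\cdot\widetilde Z_S|+|\eta\cdot\chi^{e-1}\cdot\widetilde Z_S|+\sum\alpha_{S'},\\
\beta_S&\ll|D_\infty\cdot\chi^{e-1}\cdot\widetilde Z_S|+\sum\beta_{S'}.
\end{align*}
By Lemma \ref{strata}, the image of $\widetilde Z_S$ under $\rho$ lies in the fixed variety $\overline{\rho(U_S)}$, which has dimension at most $e-r(S)$. So $\chi^e\cdot\widetilde Z_S=0$, and if $r(S)>1$ all the terms involving $\chi$ vanish.

Suppose that $r(S)=1$. Then $\chi^{e-1}\cdot\widetilde Z_S$ is numerically a linear combination, with bounded coefficients, of the curves $C=\widetilde Z_S\cap\rho^{-1}(y)$. Here $y$ is a general point of one of the $(e-1)$-dimensional components of $\overline{\rho(U_S)}$. The points of $U_S$ over $y$ with a given top level are finite in number. This number is bounded, as they form a fiber of a morphism that does not depend on $d$. Hence a general fiber of $j|_C$ maps to the set counted by $N_S(d)$ with bounded fibers, and $\eta\cdot C\ll N_S(d)$.

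Now consider a branch of $C$ over $\infty$, on which $j$ has a pole of order $u$. It contains $u$ points of a nearby fiber, whose top levels are tiled by the parallelogram with sides $1$ and $\tau$. Along the branch the lower levels are constant, so the horizontal nodes of the limit come from the horizontal cylinders of the top level. These have moduli $(h_i/\mu_i)\operatorname{Im}\tau$, so the node parameters vanish to the orders $u\,h_i/\mu_i$. The branch thus meets $D_\infty$ with multiplicity $u\min(1,\sum h_i/\mu_i)$, which is the sum of the weights of the $u$ points. Summing over the branches, we get $D_\infty\cdot C\ll N'_S(d)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{degrees}]
Let $S$ be a vertical stratum with $r(S)=1$. If $S$ is bad, then $H_1(X^\top,\Sigma;\ZZ)$ has rank at most $2g-1$ by \eqref{homology}. Lemma \ref{count1} gives $N'_S(d)\leq N_S(d)=o(d^{2g-1})$.

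If $S$ is not bad, the rank is $2g$ and all the nodes are separating. Since $X^\bot$ is connected and contains the marked points, each component of $X^\top$ carries exactly one point of $\Sigma$. Lemma \ref{count2} gives $N'_S(d)=o(d^{2g-1})$.

By Lemma \ref{recursion} and induction on $\dim S$, we obtain $\alpha_S=o(d^{2g-1})$ for every bad $S$, and $\beta_S=o(d^{2g-1})$ for every $S$. Applying this to the bad divisors and to $S=W$ proves the upper bound.

For the lower bound, take a general $E$ and intersect the closure in $\cP$ of the covers of $E$ with the closure of the locus of differentials having a single zero. The primitive covers with a single ramification point are isolated points of this intersection, and their number is $\gg d^{2g-1}$ by Lemma \ref{count3}. By the refined B\'ezout theorem \cite[Section 12.3]{fulton}, the closure of the covers of $E$ has degree $\gg d^{2g-1}$ with respect to a fixed ample class on $\cP$. A large multiple of $A$ minus the pull-back of this class is ample, and the same holds for $12\eta$, which equals $F$ on $\widetilde Z$. This gives the two remaining inequalities.
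\end{proof}

\section{Birational geometry}

\subsection{Covers of a varying elliptic curve}

\begin{theorem}\label{main}
For every $g\geq4$ there are constants $d_g$ and $c_g>0$ such that, for all $d\geq d_g$, the moduli space $H_{g,d}$ is of general type, with canonical volume at least $c_g\,d^{2g-1}$.
\end{theorem}

Let $Y$ be the normalization of the coarse space of $\widetilde Z/\Sn$. It is a projective model of $H_{g,d}$. All the classes that we use are $\Sn$-invariant, so they define $\mathbb{Q}$-Cartier classes on $Y$. We set $D:=D_{\rm bad}+D_\infty$. We show that a fixed multiple of $D$ takes care of the singularities over $D$, and then that subtracting it costs almost no volume.

\begin{lemma}\label{extend}
Let $g\geq4$. There is a constant $b$, independent of $d$, such that for $k$ sufficiently divisible every section of $k(L-\frac38T-J-bD)$ on $Y$ is a $k$-canonical form that is regular on a smooth projective model of $H_{g,d}$.
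\end{lemma}

\begin{proof}
Such a section $\theta$ is a rational $k$-canonical form, because $L$ restricts to $K_{\cG}$. Let $v$ be a divisorial valuation. We must show that $\ord^{\log}_v\theta\geq k$.

Suppose that $v(D)=0$. By Lemma \ref{cusp} the center of $v$ lies outside $D_h\cup D_{\rm bad}$, and $E$ does not degenerate. So the limit curve is of compact type, the cover extends to it, and only rational components are contracted. Thus $v$ has a center on $\cG$, and we conclude by \eqref{logord} and Lemma \ref{reidtai}.

Suppose that $v(D)>0$. Then $v(D)\geq1/b_1$, where $b_1$ is such that $b_1D$ is Cartier on the coarse space of $\widetilde W/\Sn$. Also $v(\mathfrak a)\leq b_2\,v(D)$ for a constant $b_2$, since $\mathfrak a$ vanishes on $W$ only along $D_{\rm bad}$.

The logarithmic cotangent bundle of $\Mb_g$ is $\pi_*\omega_\pi^2$, and that of $\Mb_{1,1}$ pulls back to $\eta^2$ by the proof of Lemma \ref{cusp}. Choose a local logarithmic $(n-1)$-form on $\Mb_g$ whose image under \eqref{wedge} generates $\mathfrak aQ$ at $v$. Take its wedge product with a local generator of the logarithmic $1$-forms on $\Mb_{1,1}$. Over a finite extension of the valuation ring we obtain a top form $\xi$ that generates $\mathfrak aQ\otimes\eta^2$. Logarithmic forms pull back to logarithmic forms, so $\xi$ has non-negative logarithmic order. As a section of $(Q\otimes\eta^2)^k$, the form $\theta$ vanishes to order at least $kb\,v(D)$. Comparing $\theta$ with $\xi^k$, we get
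\[
\ord_v^{\log}\theta\geq kb\,v(D)-k\,v(\mathfrak a)\geq k(b-b_2)\,v(D).
\]
This is at least $k$ for $b:=b_1+b_2$.
\end{proof}

\begin{lemma}\label{volume}
For every fixed rational $b>0$ we have $\vol_Y(A-bD)\geq A^n\cdot Y-o(d^{2g-1})$.
\end{lemma}

\begin{proof}
After rescaling, we may assume that $A$ and $D$ are Cartier on the coarse space of $\widetilde W/\Sn$, and that $b$ is an integer. Choose a linear combination $H$ of $A$, $F$ and $D_\infty$ such that $H$ and $H+D$ are very ample on that space. For $0\leq i<bk$, the difference
\[
k(A+bH)-(kA-iD)=(bk-i)H+i(H+D)
\]
is base point free. Subtracting $D$ one copy at a time, we therefore get
\[
h^0(Y,kA-kbD)\geq h^0(Y,kA)-bk\,h^0\big(D|_Y,\,k(A+bH)\big).
\]
As $A$ is nef on $Y$ and $A+bH$ is ample, asymptotic Riemann--Roch gives
\begin{equation}\label{morse}
\vol_Y(A-bD)\geq A^n\cdot Y-nb\,(A+bH)^{n-1}\cdot D\cdot Y .
\end{equation}

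On $\widetilde W$ we have $(F-D_\infty)(D_h-D_\infty)=0$. A general fiber of $\widetilde Z\to\mathbb{P}^1$ meets neither $D_h$ nor $D_\infty$, so $D_\infty^2=D_\infty\cdot D_h$ numerically on $\widetilde Z$. Using also $F=12\eta$, we can expand the last term of \eqref{morse} as a fixed linear combination of numbers $\gamma\cdot D_{\rm bad}\cdot\widetilde Z$ and $\gamma\cdot D_\infty\cdot\widetilde Z$, where each $\gamma$ is a product of divisor classes of $W$. These are $o(d^{2g-1})$ by Proposition \ref{degrees}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The morphism $W\to\cP$ is finite over the locus of smooth curves with simple zeros. So there is $\epsilon>0$ such that $A_{\cP}-\epsilon A$ has stable base locus in the boundary of $W$. By Lemma \ref{decomp},
\[
L-\tfrac38T-J-bD=\epsilon\left(A-\tfrac b\epsilon D\right)+(A_{\cP}-\epsilon A)+(a-4)\eta+M .
\]
The last three terms are effective on $Y$: the class $\eta$ is semiample on $Y$, and the general point of $Y$ lies outside the base loci of the other two. The constants $\epsilon$ and $b$ do not depend on $d$. By Lemmas \ref{extend} and \ref{volume}, the canonical volume of $H_{g,d}$ is at least $\epsilon^nA^n\cdot Y-o(d^{2g-1})$. We conclude by Proposition \ref{degrees}.
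\end{proof}

\begin{corollary}\label{locus}
For $g\geq4$ and $d\geq d_g$, the $d$-elliptic locus in $M_g$ is of general type.
\end{corollary}

\begin{proof}
We show that $H_{g,d}$ maps birationally onto this locus. The morphism $\cH\to\cM_g$ is unramified. Its tangent space consists of the classes in $H^1(T_X)$ that send $\omega$ to a multiple of $\bar\omega$. So its conormal space is $\omega\cdot\omega^\perp$, where $\omega^\perp\subset H^0(K_X)$ is the hyperplane orthogonal to $\omega$.

If a general curve $X$ of the image had two preimages $\omega_1$ and $\omega_2$, we would have $\omega_1\cdot\omega_1^\perp=\omega_2\cdot\omega_2^\perp$. By Clifford's theorem, a hyperplane of $H^0(K_X)$ has at most two base points, counted with multiplicity. Comparing base divisors, we see that $\omega_1/\omega_2$ has degree at most $2$, so $X$ is hyperelliptic. The hyperelliptic involution is then an automorphism of the cover. This is impossible, as $\cH$ has trivial generic stabilizer.
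\end{proof}

\subsection{Covers of a fixed elliptic curve}

\begin{theorem}\label{fixed}
For every $g\geq3$ there are constants $d'_g$ and $c'_g>0$ such that, for all $d\geq d'_g$ and for every elliptic curve $E$, the moduli space $H_{g,d}(E)$ is of general type, with canonical volume at least $c'_g\,d^{2g-1}$.
\end{theorem}

\begin{proof}
By Lemma \ref{strata}, no component of the fiber of $Y$ over $j(E)$ lies in the boundary. Let $Y_E$ be the normalization of this fiber in the function field of $H_{g,d}(E)$. Intersection numbers on $Y_E$ equal those on $F\cdot\widetilde Z$, up to a positive factor that takes finitely many values. Proposition \ref{degrees} therefore gives
\[
A^{n-1}\cdot Y_E\gg d^{2g-1},\qquad
A^{n-2}\cdot D_{\rm bad}\cdot Y_E\ll A^{n-1}\cdot D_{\rm bad}\cdot\widetilde Z=o(d^{2g-1}).
\]
On $Y_E$ the classes $\eta$ and $D_\infty$ are zero, and $L$ restricts to the canonical bundle of the fiber of $\cG$. The automorphisms of that fiber preserve $\omega$. So the proof of Lemma \ref{extend} applies, with Lemma \ref{age} in place of Lemma \ref{reidtai}, and with $\xi$ a logarithmic $(n-1)$-form on $\Mb_g$. It shows that the sections of $k(L-bD_{\rm bad})$ are regular $k$-canonical forms.

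By the second part of Lemma \ref{decomp}, the class $L-\epsilon A$ is effective on $Y_E$ for a fixed $\epsilon>0$. The analogue of \eqref{morse} on $Y_E$ now shows that the canonical volume is at least $\epsilon^{n-1}A^{n-1}\cdot Y_E-o(d^{2g-1})$.
\end{proof}

\section{Appendix - Some counts of square-tiled surfaces}

We prove here the three counts used in Proposition \ref{degrees}. A \emph{square-tiled surface} with $d$ squares is a degree-$d$ cover $X\to\CC/\ZZ[i]$, possibly disconnected, together with a set $\Sigma$ of points over the origin that contains the ramification points and meets every component. We fix the genera of the components and the ramification orders at the points of $\Sigma$, and we let $m$ be the rank of $H_1(X,\Sigma;\ZZ)$.

The horizontal saddle connections between points of $\Sigma$ cut $X$ into $c\geq1$ cylinders, glued according to one of finitely many diagrams. Given the diagram, the surface is determined by the following data \cite{zorich}:
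\begin{enumerate}
\item the vector $w$ of the lengths of the saddle connections, which lies in a fixed lattice of rank $m-c$ and has entries at most $d$;
\item the heights $h_i\geq1$, subject to $\sum h_i\mu_i=d$, where the circumferences $\mu_i$ are linear functions of $w$;
\item a twist in $\ZZ/\mu_i\ZZ$ for each cylinder.
\end{enumerate}

\begin{lemma}\label{count1}
The number of these surfaces with $d$ squares is $o(d^m)$.
\end{lemma}

\begin{proof}
Fix a diagram and $\epsilon>0$. If $\mu_i\geq\epsilon d$ for all $i$, the heights are at most $1/\epsilon$. For given heights, $w$ lies on an affine hyperplane, and there are at most $d^c$ twists. So there are $O_\epsilon(d^{m-1})$ such surfaces.

Otherwise, say that $\mu_c<\epsilon d$. There are $O(d^{m-c})$ choices for $w$. For each $i<c$ there are at most $d$ choices for the height and the twist together. Then $h_c$ is determined, and there are at most $\epsilon d$ choices for the last twist. This gives $O(\epsilon d^m)$ surfaces, and $\epsilon$ is arbitrary.
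\end{proof}

\begin{lemma}\label{count2}
Suppose that each component contains exactly one point of $\Sigma$. Then the sum of the weights $\min(1,\sum h_i/\mu_i)$ of the surfaces with $d$ squares is $O_\epsilon(d^{m-3/2+\epsilon})$ for every $\epsilon>0$.
\end{lemma}

\begin{proof}
On each component the union of the horizontal saddle connections is connected. So the core curves of the cylinders are independent in homology, and the $\mu_i$ are independent linear functions of $w$. Given the $\mu_i$, there are thus $O(d^{m-2c})$ choices for $w$.

The weight is at most $\sum_i(h_i/\mu_i)^{1/2}$, and by symmetry it is enough to treat the first term. Set $d_i:=h_i\mu_i$, and let $\sigma_0$ and $\sigma_1$ be the number and the sum of the divisors of an integer. The contribution of the diagram is
\[
\ll d^{m-2c}\sum_{d_1+\dots+d_c=d}\sigma_0(d_1)\,d_1^{1/2}\prod_{i>1}\sigma_1(d_i)
\ \ll_\epsilon\ d^{m-2c}\cdot d^{c-1}\cdot d^{\,c-1/2+\epsilon}.\qedhere
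\]
\end{proof}

\begin{lemma}\label{count3}
The number of primitive degree-$d$ covers of genus $g$ of a given elliptic curve with a single ramification point, up to translation, is $\gg d^{2g-1}$.
\end{lemma}

\begin{proof}
The number does not depend on the elliptic curve, so we count square-tiled surfaces. Take a cylinder of height $1$ and circumference $d$. Divide its bottom into segments of integer lengths $w_1,\dots,w_{2g-1}$, and glue them to the top in the reverse order, with any of the $d$ twists. Since the number of segments is odd, all their endpoints are identified. We obtain a surface of genus $g$ with a single ramification point, and each surface arises in a bounded number of ways.

The cover is primitive when $\gcd(w_i)=1$. Among the $\binom{d-1}{2g-2}$ choices for $w$, the proportion divisible by a prime $p$ is at most $p^{-(2g-2)}$. So at least half of them are coprime, and we obtain $\gg d^{2g-2}\cdot d$ covers.
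\end{proof}

\end{document}
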